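\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}

\title[Small zeros of forms]{Small zeros of forms and short sums of trace functions over fractions}
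\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral form of any degree in at least three variables, with a non-singular zero modulo each prime factor of a squarefree integer $q$. We prove that $F(\bx)\equiv0\pmod q$ has a non-zero solution of size $O(q^{5/8+\varepsilon})$, uniformly in the coefficients of $F$. This breaks, in every degree, the barrier $q^{2/3}$ set for ternary forms by the geometry of numbers, which D.~R.~Heath-Brown (2016) broke in degree two. The proof rests on a power saving for sums of arbitrary oscillating trace functions modulo $q$ over Farey fractions of order $q^{1/4+\varepsilon}$. We also apply this bound to elliptic curves over prime fields.
\end{abstract}

\keywords{Small solutions of congruences, trace function, Farey fractions, Burgess method}
\subjclass[2020]{11D79, 11L40, 11T23}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

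\subsection{Motivations and backgrounds}
For a form $F\in\Z[X_1,\ldots,X_s]$ of degree $d$ and an integer $q\ge1$, put
\[
m(F;q)=\min\{\|\bx\|:~\bx\in\Z^s\setminus\{\mathbf 0\},\ F(\bx)\equiv0\pmod q\},
\]
where $\|\cdot\|$ is the maximum norm. It is a classical problem to bound $m(F;q)$ independently of the coefficients of $F$.

Much is known when there are many variables. Schmidt~\cite{Sc85} obtained $m(F;q)\ll q^{1/2+\varepsilon}$ for $s$ large in terms of $d$ and $\varepsilon$. Exponential sums give exponents of the shape $1/2+O(1/s)$ for diagonal forms (see Baker~\cite{Ba83}) and for forms which are non-singular modulo a prime. For quadratic forms in $s\ge4$ variables modulo a prime, the exponent $1/2$ was reached by Heath-Brown~\cite{HB85} and Cochrane~\cite{Co91}.

Three variables are harder. Any zero of a ternary form modulo a prime $p$ can be rescaled, by Minkowski's theorem, to give
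\begin{equation}\label{eq:barrier}
m(F;p)\le p^{2/3},
\end{equation}
and completing the counting function by additive characters does no better. Schinzel, Schlickewei and Schmidt~\cite{SSS80} obtained the same exponent for ternary quadratic forms and all moduli. Without a hypothesis on $F$ it is sharp. Indeed, let $\nu$ be a quadratic non-residue and $b=\lfloor p^{1/3}\rfloor$. Modulo $p$, the zeros of
\begin{equation}\label{eq:example}
(X_2-bX_1)^2-\nu(X_3-bX_2)^2
\end{equation}
are the multiples of $(1,b,b^2)$, and so $m(F;p)\gg p^{2/3}$; compare~\cite{HB16}.

The form~\eqref{eq:example} defines a pair of conjugate lines, and its only zero is their point of intersection. One may ask whether the exponent $2/3$ can be lowered once such examples are excluded. Heath-Brown~\cite{HB16} answered this in degree two. He proved that $m(F;q)\ll q^{5/8+\varepsilon}$ for ternary quadratic forms, when $q$ is odd, squarefree and coprime to the determinant. His proof depends on a method of Chang~\cite{Ch09} which is special to binary quadratic forms. As far as we know, no improvement of~\eqref{eq:barrier} has been published for general ternary forms of any degree $d\ge3$.

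\subsection{Bounds for small zeros of forms}
We answer the question in all degrees.

\begin{theorem}\label{thm:zeros}
Let $s\ge3$, $d\ge1$ and $\varepsilon>0$. Let $q$ be squarefree, and let $F\in\Z[X_1,\ldots,X_s]$ be a form of degree $d$. Assume that, for every prime $p\mid q$, the reduction of $F$ modulo $p$ is divisible by an absolutely irreducible form with coefficients in $\F_p$. Then
\[
m(F;q)\ll q^{5/8+\varepsilon},
\]
with an implied constant that is a function of $s$, $d$ and $\varepsilon$ alone.
\end{theorem}

The hypothesis at $p$ holds whenever $F$ has a non-singular zero modulo $p$. In that case exactly one irreducible factor of $F$ over $\overline\F_p$ vanishes at this zero, so a scalar multiple of that factor is fixed by Frobenius. The singular locus of $F$ is otherwise unrestricted.

\subsection{Our approach via trace functions and Farey shifts}
The first step follows Heath-Brown~\cite{HB16}. Suppose that a rational line of height $H$ meets the plane curve $F=0$ in an $\F_p$-point for every $p\mid q$. Minkowski's theorem, applied on that line, then yields a zero of size $(qH)^{1/2}$. We search for such a line in a pencil, whose members are indexed by fractions $m/n$. The number of $\F_p$-points of the curve on the line with index $z$ is $1+K_p(z)$, where $K_p$ is a trace function with no trivial component. We thus need cancellation in
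\begin{equation}\label{eq:sum-intro}
\sum_{m,n\le H}\ \prod_{p\mid q}K_p(m/n)
\end{equation}
for $H=q^{1/4+\varepsilon}$.

For $d\ge3$ the monodromy of $K_p$ is usually non-abelian, and $K_p$ has no multiplicative structure. We use a symmetry of the range of summation instead. The Farey dissection of a small order $G$ cuts the fractions of height at most $H$ into about $G^2$ pieces. A typical piece is the image, under a matrix of $\SL_2(\Z)$, of a set of fractions of height about $H/G$. These matrices take over the role of the additive shifts in Burgess's method. Shifts can be averaged once there are more than $q^{1/2}$ base points. Here there are about $(H/G)^2$ of them, which explains the exponent $1/4$.

\subsection{Background on sums of trace functions}
Completion in one variable gives cancellation in~\eqref{eq:sum-intro} only for $H>q^{1/2}$. For Dirichlet characters, Burgess~\cite{Bu62} reached $p^{1/4+\varepsilon}$. His shifts were adapted to other summands by Friedlander and Iwaniec~\cite{FI85} and by Fouvry and Michel~\cite{FM98}. In this line of work, Fouvry, Kowalski, Michel and Sawin~\cite{FKMS25} have estimated bilinear forms with kernels $K_p(m^bn^c)$ under a hypothesis on the monodromy group. For two variables of equal length, their Type~I bound is non-trivial beyond $p^{1/3}$.

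The exponent $1/3$ also occurs for characters evaluated at binary forms, in the work of Burgess~\cite{Bu68} for degree two and of Pierce and Xu~\cite{PX20} for general degree. Chang~\cite{Ch09} reached $1/4$ for binary quadratic forms by working in $\F_{p^2}$, and Heath-Brown~\cite{HB16} extended her result to squarefree moduli.

\subsection{New results about sums of trace functions}
For each $p$ we fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\C$. For $c\ge1$, let $\cK_p(c)$ be the set of functions $K:\PP^1(\F_p)\to\C$ with $|K|\le c$ which arise as follows. There are a non-empty finite Galois-stable set $\Sigma\subset\PP^1(\overline\F_p)$ and a lisse $\overline{\mathbb Q}_\ell$-sheaf $\sF$ on $U=\PP^1\setminus\Sigma$, possibly zero, such that
\begin{itemize}
\item[(i)] $\sF$ is pure of weight $0$, and its trace function equals $K$ on $U(\F_p)$;
\item[(ii)] no geometric Jordan--H\"older factor of $\sF$ is trivial;
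\item[(iii)] $\operatorname{rank}\sF+\sharp\Sigma+\sum_{\sigma\in\Sigma}\operatorname{Swan}_\sigma\sF\le c$.
\end{itemize}
Nothing else is assumed about the monodromy group.

We write Farey fractions as vectors:
\[
\cF_H=\{(m,n)\in\Z^2:~0<m\le n\le H,\ \gcd(m,n)=1\}.
\]
Thus $\sharp\cF_H\asymp H^2$. A primitive vector $\bv\in\Z^2$ defines a point of $\PP^1(\F_p)$ for every $p$, and $K(\bv)$ denotes the value of $K$ at this point.

\begin{theorem}\label{thm:sum}
Let $c\ge1$, $\varepsilon>0$, and let $r\ge4$ be an integer. Let $q$ be squarefree, and let $K_p\in\cK_p(c)$ for each $p\mid q$. Then, for every integer $H\ge1$,
\[
\sum_{\bv\in\cF_H}\prod_{p\mid q}K_p(\bv)\ll_{c,r,\varepsilon}
H^2q^{\varepsilon}\left(q^{\frac12+\frac3r}\left(\frac1{H^2}+\frac1q\right)\right)^{\frac1{4r}}.
\]
\end{theorem}

Suppose that $H\ge q^{1/4+\eta}$ with $0<\eta\le1/4$, and take $r=\lceil3/\eta\rceil\le13/(4\eta)$. The expression in the outer brackets is then at most $2q^{-\eta}$, and $\eta/(4r)\ge\eta^2/13$. This gives the following bound.

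\begin{corollary}\label{cor:range}
Let $q$ and $K_p$ be as in Theorem~\ref{thm:sum}. If $0<\eta\le1/4$ and $H\ge q^{1/4+\eta}$, then
\[
\sum_{\bv\in\cF_H}\prod_{p\mid q}K_p(\bv)\ll_{c,\eta}H^2q^{-\eta^2/14}.
\]
\end{corollary}

Theorem~\ref{thm:zeros} is deduced from Corollary~\ref{cor:range} in Section~\ref{sec:zeros}. We record two further consequences. The first is a Sato--Tate law for a rational parameter, valid for each large prime. For results of this type on average over primes, see~\cite{BSSV18}.

\begin{corollary}\label{cor:ST}
Fix $D\ge1$, $\eta>0$ and $0\le\alpha<\beta\le\pi$. Let $f,g\in\F_p[T]$ have degree at most $D$, and suppose that
\[
E_T:~y^2=x^3+f(T)x+g(T)
\]
is an elliptic curve with non-constant $j$-invariant. For a smooth fibre $E_t$, $t\in\F_p$, write $\sharp E_t(\F_p)=p+1-2\sqrt p\cos\theta_t$ with $\theta_t\in[0,\pi]$. If $H\ge p^{1/4+\eta}$, the proportion of $(m,n)\in\cF_H$ for which $\theta_{m/n}$ is defined and lies in $[\alpha,\beta]$ is
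\[
\frac2\pi\int_\alpha^\beta\sin^2\theta\,d\theta+o(1)
\]
as $p\to\infty$, uniformly in $f$, $g$ and $H$.
\end{corollary}

Kohel and Shparlinski~\cite{KS00} showed that the group of an elliptic curve over $\F_p$ is generated by the points whose abscissa is an integer of size at most $p^{1/2+o(1)}$. Allowing fractions halves this exponent.

\begin{corollary}\label{cor:gen}
Let $\eta>0$, let $p$ be large in terms of $\eta$, and let $H\ge p^{1/4+\eta}$. For every elliptic curve $E:y^2=x^3+ax+b$ over $\F_p$, the group $E(\F_p)$ is generated by its points with $x=m/n$, where $(m,n)\in\cF_H$ and $p\nmid n$.
\end{corollary}

\subsection{Comments}
We do not determine the best exponent in Theorem~\ref{thm:zeros}. The form $X_1^2+\cdots+X_s^2$ shows that an exponent valid for all degrees is at least $1/2$, so a gap remains. For ternary quadratic forms we claim nothing beyond~\cite{HB16}. For non-singular forms in many variables, the results recalled above are stronger than ours.

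The generating set in Corollary~\ref{cor:gen} still has more than $p^{1/2}$ elements. The gain is in its height, and no faster algorithm follows.

The combination of H\"older's inequality with a complete moment is due to Burgess~\cite{Bu62}. Changing coordinates on each Farey arc is familiar from analytic exponential sums, for example from the method of Bombieri and Iwaniec~\cite{BI86}. Lemma~\ref{lm:products} is a standard type of estimate for sums of products; see~\cite{FKM15}.

\subsection{Notation and conventions}
The symbols $O$, $\ll$ and $\asymp$ have their usual meaning. Implied constants may depend on $c$, $d$, $r$, $s$, $\eta$ and $\varepsilon$, but never on $q$, $H$, the functions $K_p$ or the coefficients of $F$. A factor $q^{o(1)}$ stands for a quantity which is $O(q^\varepsilon)$ for every $\varepsilon>0$. In particular $C^{\omega(q)}\le q^{o(1)}$ for fixed $C$, where $\omega(q)$ counts the prime factors of $q$. The letter $p$ is reserved for primes, and $\sharp$ denotes cardinality. For squarefree $q$ we put
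\[
\cP_q=\prod_{p\mid q}\PP^1(\F_p).
\]
Matrices act on vectors as on columns.

\section{Preliminaries}

\subsection{Complete sums of products}

\begin{lemma}\label{lm:products}
Let $K\in\cK_p(c)$, with associated set $\Sigma$. Let $\gamma_1,\ldots,\gamma_k\in\SL_2(\F_p)$, and let each $K^{(i)}$ be $K$ or $\overline K$. Assume that one of the sets $\gamma_i^{-1}\Sigma$ is disjoint from all the others. Then
\[
\sum_{z\in\PP^1(\F_p)}\prod_{i=1}^kK^{(i)}(\gamma_iz)\ll_{c,k}p^{1/2}.
\]
In particular, $\sum_zK(z)\ll_c p^{1/2}$.
\end{lemma}

\begin{proof}
Say that the distinguished index is $1$. Let $\sF_i$ be $\gamma_i^*\sF$ if $K^{(i)}=K$, and its dual otherwise. By purity, $\sF_i$ has trace function $K^{(i)}(\gamma_iz)$ outside $\gamma_i^{-1}\Sigma$. Put
\[
V=\PP^1\setminus\bigcup_i\gamma_i^{-1}\Sigma,\qquad \sG=\bigotimes_{i\ge2}\sF_i.
\]
The points outside $V$ contribute $O(1)$.

Suppose that $H^2_c(V_{\overline\F_p},\sF_1\otimes\sG)\ne0$. Then there is a non-zero geometric morphism $\sF_1\to\sG^\vee$ on $V$. Its image is a quotient of $\sF_1$, so it is unramified outside $\gamma_1^{-1}\Sigma$. It is also a subsheaf of $\sG^\vee$, so it is unramified on $\gamma_1^{-1}\Sigma$. Since $\PP^1_{\overline\F_p}$ is simply connected, the image is geometrically trivial. This contradicts~(ii).

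Thus $H^2_c=0$, and $H^0_c=0$ because $V$ is affine. By~(iii) and the Grothendieck--Ogg--Shafarevich formula, $\dim H^1_c\ll_{c,k}1$. The trace formula and Deligne's theorem~\cite[Th\'eor\`eme~3.3.1]{De80}, by which the Frobenius eigenvalues on $H^1_c$ have modulus at most $p^{1/2}$, give the result.
\end{proof}

\subsection{Counting matrices}
The next bound must hold for moduli of any size relative to the matrices.

\begin{lemma}\label{lm:matrices}
Let $f$ be squarefree, and let $z_p,\sigma_p\in\PP^1(\overline\F_p)$ be given for each $p\mid f$. For $G\ge1$, the number of $\gamma\in\SL_2(\Z)$ with entries in $[-G,G]$ and $\gamma z_p=\sigma_p$ for all $p\mid f$ is
\[
\ll_\varepsilon\frac{G^{2+\varepsilon}}{\min\{G,f^{1/4}\}}.
\]
\end{lemma}

\begin{proof}
The condition at $p$ is the vanishing of a non-zero $\overline\F_p$-linear form in the entries of
\[
\gamma=\begin{pmatrix}a_1&a_2\\ b_1&b_2\end{pmatrix}.
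\]
It defines a proper subspace of $\F_p^4$. Hence all our matrices lie in a sublattice of $\Z^4$ of index at least $f$. By Minkowski's theorem, the dual lattice contains a vector $\xi\ne\mathbf0$ of length $O(f^{-1/4})$. The scalar product $\xi\cdot\gamma$ is an integer, so it takes $O(1+Gf^{-1/4})$ values. It is therefore enough to show that an affine hyperplane contains $O(G^{1+\varepsilon})$ of our matrices.

By Cramer's rule, the integer points of $[-G,G]^4$ in a given hyperplane satisfy an equation
\begin{equation}\label{eq:hyperplane}
\alpha_1a_1+\alpha_2a_2+\beta_1b_1+\beta_2b_2=\kappa
\end{equation}
with integer coefficients of size $O(G^4)$ and with non-zero left-hand side. After interchanging rows or columns, we may assume that $\beta_2\ne0$ and that $a_1b_2-a_2b_1=\delta$ for a fixed $\delta=\pm1$. Eliminating $b_2$, we find
\[
(\beta_2a_2+\beta_1a_1)(\beta_2b_1+\alpha_2a_1)=P(a_1),
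\]
where
\[
P(X)=(\alpha_2\beta_1-\alpha_1\beta_2)X^2+\beta_2\kappa X-\delta\beta_2^2.
\]
If $P(a_1)\ne0$, the divisor bound leaves $O(G^\varepsilon)$ pairs $(a_2,b_1)$. Since $P(0)\ne0$, at most two values of $a_1$ have $P(a_1)=0$, and each leaves $O(G)$ pairs. In all cases~\eqref{eq:hyperplane} determines $b_2$.
\end{proof}

\subsection{Counting fractions in residue classes}

\begin{lemma}\label{lm:multiplicity}
Let $q$ be squarefree and $z\in\cP_q$. A box $[0,X]\times[0,Y]$ contains at most $1+2XY/q$ primitive vectors which reduce to $z$.
\end{lemma}

\begin{proof}
Order these vectors by slope. The determinant of two consecutive ones is a non-zero multiple of $q$, so together with the origin they span a triangle of area at least $q/2$. These triangles lie in the box and have disjoint interiors.
\end{proof}

\begin{lemma}\label{lm:classes}
Let $e$ be squarefree and $z\in\cP_e$. The number of $\bv\in\cF_H$ which reduce to $z$ is
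\[
\sharp\cF_H/\sharp\cP_e+O(H\log 2H),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq\Z^2$ be the lattice of vectors which lie on the line $z_p$ modulo each $p\mid e$. For $k\le H$, the lattice $\Lambda\cap k\Z^2$ has index $k^2e/\gcd(k,e)$, and its non-zero vectors have length at least $k$. It therefore has
\[
\frac{H^2\gcd(k,e)}{2k^2e}+O(H/k)
\]
points with $0<m\le n\le H$. By M\"obius inversion, the required number is $M+O(H\log2H)$ with $M$ independent of $z$. Averaging over $z$ determines $M$ up to the same error.
\end{proof}

\subsection{Plane sections and projections}

\begin{lemma}\label{lm:section}
Let $s\ge3$ and $d\ge1$. Let $q$ be squarefree, with all prime factors large in terms of $s$ and $d$. For each $p\mid q$, let $F_p\in\F_p[X_1,\ldots,X_s]$ be an absolutely irreducible form of degree at most $d$. Then there is an integral $s\times3$ matrix $A$, with entries of size at most $q^{o(1)}$, such that for every $p\mid q$:
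\begin{itemize}
\item $A$ has rank $3$ modulo $p$;
\item the ternary form $\Phi_p(\mathbf Y)=F_p(A\mathbf Y)$ is absolutely irreducible;
\item $\Phi_p(0,0,1)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Noether's theorem~\cite[Chapter~V, Theorem~2A]{Sc76}, for each $k\ge2$ there are finitely many integral polynomials in the coefficients of a ternary form of degree $k$ which, over any field, vanish simultaneously exactly when the form is zero or fails to be absolutely irreducible. By Bertini's theorem~\cite[Th\'eor\`eme~6.3]{Jo83}, the form $F_p(A\mathbf Y)$ is absolutely irreducible for generic $A$. So, if $\deg F_p\ge2$, one of Noether's polynomials is non-zero as a polynomial in the entries of $A$. If $\deg F_p=1$ we use the constant $1$ in its place.

Multiply this polynomial by a $3\times3$ minor of $A$ and by the value of $F_p$ at the last column. We obtain a non-zero polynomial $\Upsilon_p$ over $\F_p$, of degree at most some $D=D(s,d)$, such that $\Upsilon_p(A)\ne0$ implies all three properties.

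We choose the entries of $A$ one at a time, keeping every $\Upsilon_p$ non-zero as a polynomial in the remaining entries. Each step excludes at most $D$ classes modulo each $p$. We may assume that $p>2D$. By inclusion--exclusion, at least
\[
2^{-\omega(q)}T-(D+1)^{\omega(q)}
\]
integers of $[1,T]$ avoid all excluded classes. This number is positive for $T=(2D+2)^{\omega(q)}+1$.
\end{proof}

\begin{lemma}\label{lm:projection}
Let $p>d$, and let $\Phi\in\F_p[Y_1,Y_2,Y_3]$ be an absolutely irreducible form of degree $k\le d$ with $\Phi(0,0,1)\ne0$. Then the function
\[
K(m:n)=\sharp\{t\in\F_p:~\Phi(m,n,t)=0\}-1
\]
belongs to $\cK_p(d^2)$.
\end{lemma}

\begin{proof}
The projection $\pi=(Y_1:Y_2)$ from the curve $\Phi=0$ to $\PP^1$ is finite of degree $k<p$, hence separable. So the discriminant of $\Phi$ in $Y_3$ is a non-zero binary form of degree $k(k-1)$. Let $\Sigma$ consist of its zeros and $\infty$.

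Over the complement of $\Sigma$ the map $\pi$ is \'etale. Write $\pi_*\overline{\mathbb Q}_\ell=\overline{\mathbb Q}_\ell\oplus\sF$ there. Then $\sF$ has rank $k-1$ and trace function $K$. Its monodromy group has order dividing $k!$, so $\sF$ is tame and pure of weight $0$. As the curve is geometrically irreducible, the geometric monodromy is transitive on the $k$ sheets. The permutation representation thus contains the trivial one exactly once, which proves~(ii). Finally $\operatorname{rank}\sF+\sharp\Sigma\le k^2$ and $|K|\le d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sum}}

\subsection{Initial reduction}
Put $K=\prod_{p\mid q}K_p$, viewed as a function on $\cP_q$, so that $|K|\le q^{o(1)}$. Write
\[
S=\sum_{\bv\in\cF_H}K(\bv),\qquad
\Delta=q^{\frac12+\frac3r}\left(\frac1{H^2}+\frac1q\right),\qquad
G=\lceil q^{\frac1{2r}}\rceil.
\]
The theorem is trivial if $\Delta\ge1$. We assume that $\Delta<1$, which implies $G\le H$.

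\subsection{Amplification via Farey shifts}
To consecutive terms $a_2/b_2<a_1/b_1$ of the Farey sequence of order $G$ in $[0,1]$ we attach the matrix
\[
\gamma=\begin{pmatrix}a_1&a_2\\ b_1&b_2\end{pmatrix}\in\SL_2(\Z).
\]
Let $\Gamma$ be the set of these matrices. Their entries lie in $[0,G]$, we have $b_1+b_2>G$, and the pair $(b_1,b_2)$ determines $\gamma$. In particular $\sharp\Gamma\le G^2$.

The reduced fractions with $a_2/b_2<m/n\le a_1/b_1$ correspond bijectively, through $(m,n)=\gamma\bw$, to the primitive vectors $\bw=(x,y)$ with $x\ge1$ and $y\ge0$. Hence
\begin{equation}\label{eq:dissection}
S=\sum_{\gamma\in\Gamma}\ \sum_{\substack{x\ge1,\ y\ge0,\ \gcd(x,y)=1\\ b_1x+b_2y\le H}}K(\gamma\bw).
\end{equation}
The inner sum has at most $1+H^2/(b_1b_2)$ terms.

Let $L\ge2$ be a parameter, and let $\Gamma^*$ be the set of $\gamma\in\Gamma$ with $\min\{b_1,b_2\}\ge G/L$. If the smaller denominator is $b$, then the larger one exceeds $G/2$ and lies in $(G-b,G]$, so it takes at most $b$ values. The matrices outside $\Gamma^*$ therefore account for at most
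\[
G^2+2\sum_{b<G/L}b\cdot\frac{2H^2}{bG}\le G^2+\frac{4H^2}{L}
\]
terms of~\eqref{eq:dissection}. Denoting by $S^*$ the contribution of $\Gamma^*$, we have
\begin{equation}\label{eq:S-Sstar}
|S|\le|S^*|+(G^2+H^2/L)\,q^{o(1)}.
\end{equation}

\subsection{Grouping variables}
Let $\cW$ be the set of vectors $\bw$ which occur in $S^*$. It is contained in the union of the boxes
\[
[0,LH/G]\times[0,2H/G]\qquad\text{and}\qquad[0,2H/G]\times[0,LH/G].
\]
Put $N=LH^2/G^2$. Then $\sharp\cW\ll N$. By Lemma~\ref{lm:multiplicity}, each $z\in\cP_q$ is the reduction of $O(1+N/q)$ vectors of $\cW$. We have
\[
S^*=\sum_{\bw\in\cW}\ \sum_{\gamma\in\Gamma(\bw)}K(\gamma\bw),\qquad
\Gamma(\bw)=\{\gamma\in\Gamma^*:~b_1x+b_2y\le H\}.
\]

The set $\Gamma(\bw)$ depends only on the face containing $\bw$ in the arrangement of the lines $b_1x+b_2y=H$. There are at most $G^2$ lines, and hence $O(G^4)$ faces of all dimensions. So only $O(G^4)$ different sets $\Gamma(\bw)$ occur.

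For $\boldsymbol\gamma=(\gamma_1,\ldots,\gamma_{2r})\in\Gamma^{2r}$ define
\[
T_p(\boldsymbol\gamma)=\sum_{z\in\PP^1(\F_p)}\prod_{i=1}^rK_p(\gamma_iz)\overline{K_p(\gamma_{r+i}z)},
\qquad
\fM=\sum_{\boldsymbol\gamma\in\Gamma^{2r}}\prod_{p\mid q}|T_p(\boldsymbol\gamma)|.
\]
For every subset $\Gamma'\subseteq\Gamma$, expanding the power gives
\[
\sum_{z\in\cP_q}\Bigl|\sum_{\gamma\in\Gamma'}K(\gamma z)\Bigr|^{2r}\le\fM.
\]
We apply H\"older's inequality to the sum over $\bw$, and then sort the vectors $\bw$ by the set $\Gamma(\bw)$ and by their reduction. This yields
\begin{equation}\label{eq:Holder}
|S^*|^{2r}\ll N^{2r-1}(1+N/q)\,G^4\,\fM.
\end{equation}

\subsection{Bounding the moment}

\begin{lemma}\label{lm:moment}
We have $\fM\le G^{4r}q^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
Let $\Sigma_p$ be the set associated with $K_p$. Given $\boldsymbol\gamma$ and $p\mid q$, form a graph on $\{1,\ldots,2r\}$ by joining $i\ne j$ when $\gamma_i^{-1}\Sigma_p$ meets $\gamma_j^{-1}\Sigma_p$. Let $e=e(\boldsymbol\gamma)$ be the product of the primes $p\mid q$ whose graph has no isolated vertex. Using the trivial bound for $p\mid e$ and Lemma~\ref{lm:products} for the other primes, we get
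\[
\prod_{p\mid q}|T_p(\boldsymbol\gamma)|\le e^{1/2}q^{1/2+o(1)}.
\]

If $p\mid e$, then at least $r$ vertices have a smaller neighbour, or at least $r$ vertices have a larger neighbour. So there is a divisor $f\ge e^{1/2}$ of $e$ such that the same alternative holds for all $p\mid f$. Note that $e^{1/2}\le\min\{f,q^{1/2}\}$. Reversing the tuple exchanges the two alternatives. Consequently
\begin{equation}\label{eq:M-R}
\fM\le q^{1/2+o(1)}\sum_{f\mid q}\min\{f,q^{1/2}\}\,R(f),
\end{equation}
where $R(f)$ counts the tuples $\boldsymbol\gamma$ for which, for every $p\mid f$, at least $r$ vertices have a smaller neighbour.

We claim that
\begin{equation}\label{eq:R}
R(f)\le G^{4r}(G^{-r}+f^{-r/4})\,q^{o(1)}.
\end{equation}
This is clear for $f=1$, so let $f>1$. For each $p\mid f$ we prescribe a set $I_p$ of $r$ vertices. For each $i\in I_p$ we prescribe an index $j<i$ and points $\sigma,\sigma'\in\Sigma_p$, and we require that
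\begin{equation}\label{eq:edge}
\gamma_i(\gamma_j^{-1}\sigma')=\sigma.
\end{equation}
There are at most $q^{o(1)}$ such prescriptions, and every tuple counted by $R(f)$ satisfies one of them.

Fix a prescription, and let $f_i$ be the product of the primes $p\mid f$ with $i\in I_p$. Then $f_i=f^{\tau_i}$, where $0\le\tau_i\le1$ and $\sum_i\tau_i=r$. We choose $\gamma_1,\ldots,\gamma_{2r}$ in this order. When we reach $\gamma_i$, condition~\eqref{eq:edge} says that it maps a known point to a known point for each $p\mid f_i$. By Lemma~\ref{lm:matrices}, the number of choices is at most
\[
\frac{G^2q^{o(1)}}{\min\{G,f^{\tau_i/4}\}}\le\frac{G^2q^{o(1)}}{\min\{G,f^{1/4}\}^{\tau_i}}.
\]
Taking the product over $i$ proves~\eqref{eq:R}.

Since $G^r\ge q^{1/2}$ and $r\ge4$, we have
\[
\min\{f,q^{1/2}\}(G^{-r}+f^{-r/4})\le2.
\]
The lemma now follows from~\eqref{eq:M-R} and~\eqref{eq:R}.
\end{proof}

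\subsection{Optimisation}
We insert Lemma~\ref{lm:moment} into~\eqref{eq:Holder}. As $NG^2=LH^2$, $1/N\le G^2/H^2$ and $G^6\ll q^{3/r}$, we obtain
\[
|S^*|\le NG^2\left(G^4q^{1/2}\left(\frac1N+\frac1q\right)\right)^{\frac1{2r}}q^{o(1)}
\le LH^2\Delta^{\frac1{2r}}q^{o(1)}.
\]
Choose $L=2\Delta^{-1/(4r)}$. We also have $G^2\ll q^{1/2}\le H^2\Delta\le H^2\Delta^{1/(4r)}$. So~\eqref{eq:S-Sstar} gives
\[
|S|\le H^2\Delta^{\frac1{4r}}q^{o(1)},
\]
which is Theorem~\ref{thm:sum}.

\section{Deriving Theorem~\ref{thm:zeros} from Corollary~\ref{cor:range}}
\label{sec:zeros}

\subsection{Reduction to plane curves}
Let $p_0$ be large in terms of $s$ and $d$, and let $q_0$ be the product of the primes $p\le p_0$ dividing $q$. Multiplying a solution modulo $q/q_0$ by $q_0$ shows that
\[
m(F;q)\le q_0\,m(F;q/q_0).
\]
We may thus assume that all prime factors of $q$ exceed $p_0$. Since $m(F;q)\le q$, we may also assume that $q$ is large in terms of $s$, $d$ and $\varepsilon$.

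For $p\mid q$, let $F_p$ be an absolutely irreducible form over $\F_p$ which divides $F$. Let $A$ and $\Phi_p$ be given by Lemma~\ref{lm:section}. By Lemma~\ref{lm:projection},
\[
\sharp\{t\in\F_p:~\Phi_p(m,n,t)=0\}=1+K_p(m:n)
\]
with $K_p\in\cK_p(d^2)$.

\subsection{Finding a line of small height}
Put $\eta=\min\{\varepsilon,1/4\}$ and $H=\lceil q^{1/4+\eta}\rceil$. We show that
\begin{equation}\label{eq:positive}
\sum_{\bv\in\cF_H}\prod_{p\mid q}\bigl(1+K_p(\bv)\bigr)>0.
\end{equation}
The left-hand side equals $\sum_{e\mid q}S_e$, where
\[
S_e=\sum_{\bv\in\cF_H}\prod_{p\mid e}K_p(\bv).
\]
Let $\kappa_p$ be the mean of $K_p$ on $\PP^1(\F_p)$, and put $\kappa_e=\prod_{p\mid e}\kappa_p$. By Lemma~\ref{lm:products} and the choice of $p_0$, we have $|\kappa_p|\le p^{-1/3}\le1/2$.

If $e\le H^{1/2}$, we sum Lemma~\ref{lm:classes} over $\cP_e$ and get
\[
|S_e-\kappa_e\,\sharp\cF_H|\le H^{3/2}q^{o(1)}.
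\]
If $e>H^{1/2}$, we apply Corollary~\ref{cor:range} with modulus $e$, which is allowed as $H\ge e^{1/4+\eta}$. It gives
\[
|S_e|+|\kappa_e|\,\sharp\cF_H\ll H^2\bigl(e^{-\eta^2/14}+e^{-1/3}\bigr)\ll H^{2-\eta^2/28}.
\]
Therefore
\[
\sum_{e\mid q}S_e=\sharp\cF_H\prod_{p\mid q}(1+\kappa_p)+O\bigl(H^{2-\eta^2/28}q^{o(1)}\bigr).
\]
The main term is $\gg2^{-\omega(q)}H^2$. As $H\ge q^{1/4}$, it exceeds the error term for large $q$. This proves~\eqref{eq:positive}.

\subsection{Finding a short vector on the line}
By~\eqref{eq:positive}, there are $(m,n)\in\cF_H$ and integers $t_p$ with $\Phi_p(m,n,t_p)=0$ in $\F_p$ for all $p\mid q$. The lattice
\[
\{(u,t)\in\Z^2:~t\equiv t_pu\pmod p\ \text{ for all }p\mid q\}
\]
has index $q$. By Minkowski's theorem it contains $(u,t)\ne(0,0)$ with
\[
|u|\le(q/H)^{1/2},\qquad|t|\le(qH)^{1/2}.
\]
Put $\by=(mu,nu,t)$ and $\bx=A\by$. Then $\by\ne\mathbf0$, and $\bx\ne\mathbf0$ because $A$ has rank $3$. For each $p\mid q$ we have $\by\equiv u\,(m,n,t_p)\pmod p$, so that $F_p(\bx)=\Phi_p(\by)=0$ in $\F_p$. Hence $q\mid F(\bx)$. Finally,
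\[
\|\bx\|\le(qH)^{1/2}q^{o(1)}\le q^{5/8+\eta/2+o(1)}\ll q^{5/8+\varepsilon},
\]
and Theorem~\ref{thm:zeros} is proved.

\section{Deriving Corollaries~\ref{cor:ST} and~\ref{cor:gen} from Corollary~\ref{cor:range}}

We take $q=p>3$ and may assume that $\eta\le1/4$. By Lemma~\ref{lm:multiplicity}, a bounded set of points of $\PP^1(\F_p)$ accounts for only $O(1+H^2/p)=o(H^2)$ elements of $\cF_H$.

\subsection{Frobenius angles}
Let $\Sigma$ consist of $\infty$ and the zeros of $4f^3+27g^2$. The first cohomology of the fibres $E_t$, normalised to weight $0$, is a lisse sheaf of rank $2$ outside $\Sigma$. It is tame since $p>3$. Its geometric monodromy group is $\SL_2$, because the $j$-invariant is non-constant~\cite[Lemme~3.5.5]{De80}.

For fixed $k\ge1$, its $k$-th symmetric power is thus geometrically irreducible and non-trivial. So the function
\[
t\mapsto\frac{\sin((k+1)\theta_t)}{\sin\theta_t},
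\]
extended by zero on $\Sigma$, lies in $\cK_p(c)$ for some $c=c(k,D)$. By Corollary~\ref{cor:range}, its mean over $\cF_H$ tends to $0$. Weyl's criterion for $\mathrm{SU}_2$ gives Corollary~\ref{cor:ST}.

\subsection{Generators}
Suppose that the points in Corollary~\ref{cor:gen} lie in the kernel of a non-trivial character $\psi$ of $E(\F_p)$. For $z\in\PP^1(\F_p)$ put
\[
K_\psi(z)=\sum_{\substack{P\in E(\F_p)\\ x(P)=z}}\psi(P),\qquad
K_0(z)=\sharp\{P\in E(\F_p):~x(P)=z\}-1.
\]
The Lang isogeny gives a lisse sheaf $\mathscr L_\psi$ of rank one on $E$ with trace function $\psi$. It is geometrically non-trivial, since the Lang cover is geometrically connected.

The direct image $x_*\mathscr L_\psi$ has trace function $K_\psi$. It has rank $2$ and finite monodromy, it is lisse outside the four branch points of $x$, and it is tame there. Its geometric invariants are those of $\mathscr L_\psi$, and so they vanish. Hence $K_\psi\in\cK_p(6)$. Also $K_0\in\cK_p(6)$, since on $\F_p$ it is the Legendre symbol of $z^3+az+b$.

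Our assumption means that $K_\psi(\bv)=1+K_0(\bv)$ for every $\bv\in\cF_H$; at $z=\infty$ both sides equal $1$. Summing over $\cF_H$ and applying Corollary~\ref{cor:range} to both functions, we obtain
\[
\sharp\cF_H\ll H^2p^{-\eta^2/14}.
\]
This is false for large $p$, and Corollary~\ref{cor:gen} follows.

\end{document}
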